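\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CA}{\mathcal A}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\Ptop}{\mathcal P^{\mathrm{top}}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{corA}{Corollary~\ref{cor:trees}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Systems of partial isometries of Levitt type have measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\CK$ be a finite system of partial isometries of a finite metric forest. Changing the edge lengths deforms $\CK$ within a polyhedral cone. The systems with independent generators and no family of finite orbits lie in the subcone where the domains have the same total length as the forest. We prove that, for every $\CK$, the systems of Levitt type have Lebesgue measure zero in this subcone. This applies in particular to the heart of every geometric tree with dense orbits in the boundary of Outer space.
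\end{abstract}

\section{Introduction}

A train track on a surface carries a cone of weights, each of which defines a measured lamination. Lebesgue measure on these cones gives a meaning to the words ``almost every lamination''. The theorems of Masur \cite{mas}, Veech \cite{vee} and Danthony--Nogueira \cite{dn} describe what such a lamination looks like.

\smallskip

In the boundary of Outer space, the place of train tracks is taken by systems of partial isometries. Coulbois, Hilion and Lustig \cite{chl} showed that a very small $F_N$-tree with dense orbits is encoded by the partial isometries that a basis induces on a compact subtree, the \emph{heart}. The heart is a finite subtree exactly when the tree is geometric in the sense of \cite{gl}.

The minimal components of such a finite system are of two kinds \cite{glp,bf}. Erase repeatedly the points at which only one of the generators and their inverses is defined. Either this process halts and leaves a foliated surface, or it goes on forever. Components of the second kind were discovered by Levitt \cite{lev}, and are said to be \emph{thin}, \emph{exotic}, or of \emph{Levitt type}.

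\smallskip

A system on a finite forest also has a cone $C$ of weights, made of the edge lengths compatible with its combinatorics. If the generators are independent, there is no family of finite orbits if and only if the domains have the same total length as the forest. This linear equation defines the subcone $C_0$ of \emph{balanced} weights. One would like to know how much of $C_0$ the Levitt systems fill.

The answer is known for a number of particular families. In Levitt's original family they form the Rauzy gasket. It has measure zero, by an argument of Yoccoz in \cite{lev} (see also \cite{dd,as}), and its Hausdorff dimension is less than two \cite{ahs}. Measure zero has been announced for a larger gasket arising from Novikov's problem on plane sections of periodic surfaces \cite{dhmps}. It is also known for several families of interval translation maps \cite{bt,bc,volk}. For these maps, with any number of intervals, Drach, Staresinic and van Strien \cite{dsv} proved that the Levitt case is nowhere dense. The results on measure rest on renormalization schemes found for the family at hand; Fougeron \cite{fou} gives a criterion which can be checked once such a scheme is known.

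We show that the conclusion holds for every system.

\begin{thm}\label{thm:main}
Let $\CK$ be a system of isometries on a finite forest, with cones $C\supset C_0$. In each of these two cones, the weights for which the system has independent generators and a minimal component of Levitt type form a set of Lebesgue measure zero.
\end{thm}

There is no restriction on the number of generators, on orientations, on the shape of the forest, or on coincidences between extremal points of the domains and ranges. A more precise statement is Theorem~\ref{thm:full}. The proof gives no bound on the Hausdorff dimension, and it does not treat arbitrary linear slices of $C_0$.

\smallskip

We argue by induction on the dimension of $C_0$, in two steps. In \S\ref{sec:density} we show that if Levitt systems have positive measure in some cone, then they have full measure in another. The model for this step is Kerckhoff's balancing argument \cite{ker}. Our cones are not simplicial, and the induction has no definite combinatorial form. We get around this by applying the induction hypothesis to the largest scale of a degenerating system, which turns that scale into a surface.

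In \S\ref{sec:twist} we show that no cone is filled by Levitt systems. Near a rational weight, part of the system spirals around an annulus. We cut across the spiral and glue back with an arbitrary twist. A count of the edges that join the resulting finite trees to the cut shows that some twist closes off a finite part of an orbit.

\medskip

Applications are given in \S\ref{sec:appl}. The first concerns Outer space.

\begin{corA}
Let $T$ be a geometric, minimal, very small $F_N$-tree with dense orbits, and let $C_0$ be the balanced cone of its heart with respect to a basis. The positive weights in $C_0$ whose tree has trivial arc stabilizers and a Levitt component lie in a closed set of measure zero.
\end{corA}

Since generators may reverse orientation, the theorem passes to families with symmetries, such as Dynnikov's symmetric systems \cite{dyn,skr} of any order. It also specializes to interval translation maps, with or without flips.

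\section{Systems of isometries and their weights}

In this section we describe a system of isometries by word equations, as in Makanin's algorithm \cite{mak}. We recall what we need from Rips theory, and we set up the induction.

\subsection{Patterns}

A \emph{system of isometries} $\CK=(K,\CA)$ consists of a finite metric forest $K$ and a finite set $\CA$ of isometries between closed subtrees. It has \emph{independent generators} if no non-trivial reduced word in $\CA^{\pm1}$ fixes an arc pointwise.

Subdivide $K$ so that all domains and ranges are subcomplexes, and orient the edges. Cut each domain at its branch points into arcs. Each of these arcs reads a word $u$ in the edges of $K$, and its image reads a word $v$. We keep only this information.

\begin{defn}
A \emph{pattern} $\CP$ is a finite set of \emph{letters} and a finite list of \emph{equations} $u=v$. Here $u$ and $v$ are non-empty words in the letters and their inverses, not necessarily reduced. A \emph{weight} assigns a length $y_a\ge0$ to each letter $a$, so that the two sides of each equation have equal lengths $|u|=|v|$. It is \emph{balanced} if
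\[
\chi(y):=\sum_a y_a-\sum_{u=v}|u|=0 .
\]
The weights form a cone $C(\CP)$, and the balanced weights a cone $C_0(\CP)$.
\end{defn}

The cones of $\CK$ are those of its pattern. Whenever we use $C_0(\CP)$ we assume that it contains a positive weight, and we call its dimension the \emph{dimension of $\CP$}. Measure always means Lebesgue measure on the span of a cone. A point of a rational cone is \emph{generic} if it lies in no proper rational subspace of the span.

The \emph{multiplicity} of a letter $a$ is the total number of occurrences of $a^{\pm1}$. A pattern is \emph{quadratic} if all multiplicities are $2$. A weight is balanced when the average multiplicity is $2$.

\subsection{Leaves}

Fix a weight $y$, and delete the letters of length zero. Realize each letter as an open interval. Realize each equation as a \emph{band}, which is an open interval of length $|u|$ along which both words are laid out. A point of a band where a letter of $u$ or $v$ ends is a \emph{junction}.

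We define a graph $\Gamma(y)$ whose vertices are the points of the letters. A point of a band which is not a junction is an edge, joining the two vertices given by $u$ and $v$. A junction of only one of the two words is a \emph{loose end}, attached to the vertex given by the other word. A \emph{leaf} is a connected component of $\Gamma(y)$ without loose ends. All but finitely many components are leaves. For a system $\CK$, the graph $\Gamma(y)$ is the graph of orbits with finitely many points removed.

A finite subtree of $\Gamma(y)$ can be \emph{slid}: move one vertex at unit speed in its letter, and let the others follow. This is possible until some vertex reaches an end of its letter. In the same way, a leaf which is a finite tree persists under small changes of the weight, even if some letters had length zero.

We call $y$ \emph{minimal} if all leaves are dense in the union of the letters. The first part of the next statement is Imanishi's theorem.

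\begin{thm}[{\cite[\S3 and \S6]{glp}}]\label{thm:glp}
\begin{enumerate}
\item[(1)] Apart from finitely many finite components, $\Gamma(y)$ is a disjoint union of finitely many subgraphs, each based on a finite union of open intervals. Each is either a family of parallel finite leaves, possibly with a reflection in the middle leaf, or a \emph{minimal component}, in which every connected component is dense.
\item[(2)] If $y$ is minimal and $\Gamma(y)$ is a forest, then $y$ is balanced.
\end{enumerate}
\end{thm}

Part (1) also applies after finitely many intervals of edges or vertices have been deleted, since what remains is again a finite system.

\begin{lem}[compare \cite{cost}]\label{lem:cost}
If no leaf is a finite tree, each subgraph in Theorem~\ref{thm:glp}(1) contributes at most $0$ to $\chi(y)$. If $y$ is minimal and balanced, then $\Gamma(y)$ is a forest.
\end{lem}

\begin{proof}
A family of finite leaves contributes its width times the Euler characteristic of a general leaf. In a minimal component, fix a short interval $I$. Assign to each vertex outside $I$ the first edge of a shortest path to $I$, breaking ties by a fixed order on the occurrences of letters. This assignment is injective and piecewise isometric. The contribution is therefore at most $|I|$, which is arbitrarily small.

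Suppose that $y$ is minimal and that there is a cycle. The cycle, run twice if its holonomy is a reflection, persists at nearby points. So there is a short interval of edges each of which lies on a cycle containing no other edge of that interval. Deleting this interval increases $\chi$ and creates no finite leaf. Hence $\chi(y)<0$.
\end{proof}

Let $D_0$ be the vertex set of $\Gamma(y)$. Let $D_{k+1}$ be the set of vertices of valence at least $2$ in the subgraph spanned by $D_k$. This process is the \emph{Rips machine}, in the form used in \cite{glp,ch}. It \emph{halts} if $D_k\setminus D_{k+1}$ is finite for some $k$. If no leaf is a finite tree, halting means that all vertices of all leaves lie within a uniform distance of a bi-infinite reduced path. A minimal component which is a forest is of \emph{Levitt type} if the machine does not halt on it.

\subsection{Moves}

We use two moves on a pattern with a positive weight.
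\begin{itemize}
\item A \emph{cut} divides a band in two at a junction. If the junction is a loose end, the letter to which it is attached is subdivided at that point, in all its occurrences.
\item An \emph{elimination} applies to an equation $a^{\pm1}=v$ where $v$ does not involve $a$. The equation and the letter are dropped, and $v$ is substituted for $a^{\pm1}$ everywhere.
\end{itemize}
A cut does not affect the leaves, and an elimination contracts disjoint stars in them. So moves preserve minimality, the existence of a leaf which is a finite tree, and the halting of the machine. A finite component with a loose end can be removed by successive cuts.

Two combinations of moves have names. To \emph{collapse} a letter of multiplicity one, cut its band at both ends of the letter and eliminate it. Next, suppose that the two sides of an equation begin with $a$ and $b\ne a^{\pm1}$, and that $y_a>y_b$. Cut at the end of $b$, and eliminate the initial part of $a$. The effect is to substitute $ba$ for $a$ everywhere and to cancel the initial $b$. This is a \emph{Rauzy step}, in which $a$ \emph{beats} $b$. If $a$ has multiplicity $2$, the step changes no multiplicity.

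\begin{lem}\label{lem:moves}
Suppose that a sequence of moves takes $(\CP,y)$ to $(\CP',y')$. Then $y=My'$ for a non-negative integer matrix $M$ which embeds $C(\CP')$ in $C(\CP)$ and preserves $\chi$. The same moves apply to the image of any positive weight of $\CP'$.

If $y$ is generic in $C(\CP)$ or in $C_0(\CP)$, then the corresponding cone of $\CP'$ is mapped onto a neighbourhood of $y$ in that cone, and $y'$ is generic.
\end{lem}

\begin{proof}
For each move, the old lengths are sums of new ones, and the new lengths are integer linear forms in the old ones. The inequalities needed for the move say that the new lengths are positive. Finally, a rational subcone containing a generic point has full dimension.
\end{proof}

\subsection{The exceptional set}

\begin{defn}
The \emph{exceptional set} $E(\CP)$ consists of the positive balanced weights for which no leaf is a finite tree and the Rips machine does not halt.
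\end{defn}

This is a Borel set, invariant under scaling and under moves. In dimension $1$ it is empty, because the leaves of a rational weight have bounded size. Until the end of \S\ref{sec:twist} we fix $d\ge2$ and assume:
\begin{quote}
(H) \quad $E(\CP)$ has measure zero for every pattern of dimension less than $d$.
\end{quote}

\begin{lem}\label{lem:local}
Let $y$ be a generic balanced weight for which no leaf is a finite tree.
\begin{enumerate}
\item[(1)] If the machine halts, then finitely many collapses lead to a quadratic pattern, and a neighbourhood of $y$ is disjoint from $E(\CP)$.
\item[(2)] If $\CP$ has dimension $d$ and $y\in E(\CP)$ is not minimal, then $E(\CP)$ has measure zero near $y$.
\end{enumerate}
So in dimension $d$, almost every exceptional weight is minimal, and its graph is a forest.
\end{lem}

\begin{proof}
(1) After finitely many collapses all multiplicities are at least $2$. Their average is $2$, so the pattern is quadratic. For every weight of a quadratic pattern the leaves are lines or circles. Now apply Lemma~\ref{lem:moves}.

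(2) By Theorem~\ref{thm:glp}, cuts turn $\CP$ into a disjoint union of at least two patterns $\CP_i$. By Lemma~\ref{lem:cost}, the weight $y$ is balanced on each of them. As $y$ is generic, the same holds for all balanced weights. The balanced cone is thus the product of the $C_0(\CP_i)$, each of which has dimension less than $d$. An exceptional weight is exceptional on some $\CP_i$, and (H) applies.

The last assertion follows from (2) and Lemma~\ref{lem:cost}.
\end{proof}

\section{From positive measure to full measure}\label{sec:density}

This section is devoted to the following statement.

\begin{prop}\label{prop:full}
If the exceptional set has positive measure for some pattern of dimension $d$, then it has full measure for some pattern of dimension $d$.
\end{prop}

\subsection{Concentrating sequences}

\begin{defn}
A \emph{concentrating sequence} consists of a pattern $\CP$ of dimension $d$ and linear forms $\ell_n$, positive on $C_0(\CP)\setminus\{0\}$, such that the proportion of $E(\CP)$ in
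\[
B_n=\{y\in C_0(\CP)\mid \ell_n(y)\le1\}
\]
tends to $1$.
\end{defn}

\begin{lem}\label{lem:exists}
If $E(\CP)$ has positive measure for some pattern of dimension $d$, then there is a concentrating sequence.
\end{lem}

\begin{proof}
We run the machine so that only finitely many patterns occur, using the complexity count of \cite{bf}.

Start with a generic weight, and cut every band at all the junctions of its two original words. The old letters become words in the new ones, which we call \emph{blocks}. Each letter lies in one block. Each side of an equation, called a \emph{base}, is a subword of a block or of its inverse. Let $p$ be the number of equations and $q$ the number of blocks.

A \emph{round} consists of two operations. First, collapse one after another the letters which have multiplicity one at the start of the round. A collapse replaces one equation by $i\le2$ equations, and one block by at least $i$ blocks. So $p-q$ does not increase.

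Second, as long as some block carries at most two bases, remove that block. To do so, collapse its letters of multiplicity one, working inwards from its ends. What is left, if anything, is a common base of two bands. Eliminate its letters along one of these bands, which replaces the two bands by their composition. Each removal lowers $p$ and does not increase $p-q$.

We abandon the procedure in three cases: a round starts with no letter of multiplicity one; a letter of multiplicity zero appears; or a block carries the two bases of one band and no other base. None of these happens for a minimal exceptional weight.

Conversely, suppose the procedure is never abandoned. A round only contracts edges, and it removes all vertices of valence one. A leaf which is a finite tree would therefore shrink to a point, giving a letter of multiplicity zero. If the machine halted, the letters of multiplicity one would disappear. So the weight is exceptional. By Lemma~\ref{lem:local}, $E(\CP)$ agrees up to measure zero with the set of weights for which the procedure goes on forever.

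At the end of a round we have $2p\ge3q$, so $p\le3(p-q)$ is bounded. There are at most $d+p+1$ letters, and no base repeats a letter. Hence only finitely many patterns occur at the ends of rounds, up to renaming.

Partition $\{y\in C_0(\CP)\mid\sum y_a\le1\}$ according to the first $n$ rounds. These partitions refine one another, and up to measure zero $E(\CP)$ belongs to the $\sigma$-algebra they generate. By the martingale convergence theorem there is an infinite sequence of rounds along which the proportion of $E(\CP)$ tends to $1$. By Lemma~\ref{lem:moves}, the $n$-th cell is the image under a matrix $M_n$ of the part of a cone $C_0(\CP_n)$ where $\sum_a(M_ny)_a\le1$. Pass to a subsequence on which $\CP_n$ is constant.
\end{proof}

\subsection{Orders of magnitude}

Fix a concentrating sequence; we pass to subsequences freely. The \emph{size} of a linear form $f$ on the span of $C_0(\CP)$ is
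\[
\max_{B_n}|f|=\max_v\,|f(v)|/\ell_n(v),
\]
where $v$ runs over generators of the extreme rays. We may assume that all ratios $\ell_n(v)/\ell_n(v')$ converge in $[0,\infty]$. The sizes of non-zero forms then have finitely many orders of magnitude.

Let $d_i$ be the dimension of the space of forms whose size has at most the $i$-th smallest order. We call $d_1<\dots<d_h=d$ the \emph{profile} of the sequence, and we order profiles lexicographically. We shall prove:

\begin{lem}\label{lem:improve}
If $h\ge2$, there is a concentrating sequence with a larger profile.
\end{lem}

This implies Proposition~\ref{prop:full}. Indeed, there are finitely many profiles, so some concentrating sequence has $h=1$. After rescaling, a subsequence of the $\ell_n$ converges to a form which is positive on $C_0(\CP)\setminus\{0\}$. The $B_n$ then converge to a convex body in which $E(\CP)$ has full measure.

\smallskip

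In a convex body of dimension $d$, the proportion of points where a non-zero linear form satisfies $|f|\le\eta\max|f|$ tends to $0$ with $\eta$, uniformly. Consequently:
\begin{quote}
(R) \quad If the cone obtained by a fixed sequence of moves contains a proportion of $B_n$ that is bounded below, then restricting the $\ell_n$ to it gives a concentrating sequence. Every form keeps its order of magnitude, so the profile is unchanged.
\end{quote}

Assume $h\ge2$. Rescale so that the largest order is $1$, and let $\eps_n\to0$ represent the next order. Let $W$ be the cone spanned by the rays on which $\ell_n$ is bounded. It is a face of $C_0(\CP)$. Indeed, if $w\in W$ and $v$ lies in the smallest face containing $w$, then $w-\eta v\in C_0(\CP)$ for some $\eta>0$, so $\ell_n(v)$ is bounded.

Call a letter \emph{small} if its length vanishes on $W$, and \emph{large} otherwise. Small letters have size $O(\eps_n)$. Deleting them gives the \emph{top pattern} $\Ptop$. We have $C_0(\Ptop)=W$ and $0<\dim W<d$.

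\begin{lem}\label{lem:top}
Let $w$ be generic in $W$.
\begin{enumerate}
\item[(1)] No leaf of $\Gamma(w)$ is a finite tree.
\item[(2)] The result of any finite sequence of moves on $(\Ptop,w)$ is the top pattern of a concentrating sequence with the same profile.
\end{enumerate}
\end{lem}

\begin{proof}
Scale $w$ so that $\ell_n(w)\le1/2$ for all $n$. For $\eta\le1/2$, the set $w+\eta B_n$ lies in $B_n$, fills the proportion $\eta^d$ of it, and is within $O(\eta)$ of $w$. It meets $E(\CP)$ for large $n$. So $w$ is a limit of exceptional weights, which gives (1).

For (2) it is enough to treat one move. A cut of $\Ptop$ takes place at an end of a large letter, and we cut $\CP$ at the same end. To eliminate a large letter in $\CP$, we first cut at both of its ends. There are finitely many possible outcomes, each with a closed cone. For small $\eta$, only the cones which contain $w$ meet $w+\eta B_n$. Along a subsequence one of them satisfies the hypothesis of (R).

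The length of a new letter is a rational linear form. It is small if and only if it vanishes on $W$, that is, if and only if it vanishes at $w$. So the new top pattern is the required one.
\end{proof}

By (H) and Lemma~\ref{lem:top}(1), the machine halts for some generic $w\in W$. By Lemmas~\ref{lem:local}(1) and \ref{lem:top}(2), we may then assume that $\Ptop$ is quadratic. Among the concentrating sequences with the given profile and a quadratic top pattern, choose one with the fewest large letters.

Fix an equation of $\Ptop$. For generic $w\in W$, apply Rauzy steps to it for as long as possible. We never reach two different initial letters of equal length, since one of them could then be eliminated. So there are two cases:
\begin{enumerate}
\item[(a)] for some generic $w$ we reach initial letters $a$ and $a^{\pm1}$;
\item[(b)] for every generic $w$ the Rauzy steps go on forever.
\end{enumerate}
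In case (a), Lemma~\ref{lem:top} allows us to assume that these initial letters are present from the start.

In both cases we cut the corresponding band of $\CP$ at the beginning of whichever large letter comes first. This subdivides at most a small letter, and (R) applies to one of the outcomes. So we may assume that one side of the equation in $\CP$ begins with a large letter $a$.

\subsection{Proof of Lemma~\ref{lem:improve} in case (a)}

The equation reads $a\cdots=s\,a^{\pm1}\cdots$, where $s$ is a word in small letters. The inequality $y_a>|s|$ holds on a proportion of $B_n$ tending to $1$. Under this inequality, $\Gamma(y)$ has a loop if the exponent is $-1$ or if $s$ is empty. This would contradict Lemma~\ref{lem:local}. So the equation is $a\cdots=sa\cdots$ with $s$ non-empty, and $a$ occurs nowhere else.

The weight $e_a$ supported on $a$ is therefore balanced. We have $C_0(\CP)=\R_{\ge0}e_a\oplus C'$, where $C'=\{y_a=0\}$. Letting $a$ beat all letters of $s$ returns the same pattern. Thus, on each half-line parallel to $e_a$, the set $E(\CP)$ is periodic with period $|s|$.

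For $y'\in C'\cap\frac12B_n$, let $\delta(y')$ be the proportion of a period above $y'$ which lies outside $E(\CP)$. The fibre of $B_n$ above $y'$ has length bounded below, while $|s|=O(\eps_n)$. So the average of $\delta$ tends to $0$. The same holds for the average weighted by $|s|$, because the maximum of a non-negative linear form on a convex body is at most a dimensional constant times its mean. Hence the proportion of $E(\CP)$ in
\[
B_n'=\{y\in\tfrac12B_n\mid y_a\le|s|\}
\]
tends to $1$.

Let $\rho_n$ be the size of $|s|$. On $B_n'$, the forms which vanish at $e_a$ keep their orders of magnitude. All other forms have order at least $\rho_n$, and $y_a$ has order $\rho_n$. So the entry of the profile belonging to $\rho_n$ increases, and the earlier entries are unchanged.

Finally, the cone $\{y_a\le|s|\}$ is a finite union of cones obtained by cutting the band at the end of the initial $a$. Restrict to one of them as in (R).\qed

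\subsection{Proof of Lemma~\ref{lem:improve} in case (b)}

Let $a$ beat the small letters at the beginning of the other side. By (R) we may then assume that both sides begin with large letters.

We lift each Rauzy step of $\Ptop$ to $\CP$ as follows. The winner beats the loser, and then beats the small letters which follow, up to the next large letter. This next letter differs from the winner and from its inverse, since we are in case (b).

Let $\gamma$ be a finite sequence of steps followed by some generic $w$, and let $W_\gamma\subset W$ be its cone. The lift of $\gamma$ gives a pattern $\CP_\gamma$ and a matrix $M_\gamma$. The matrix does not change the lengths of small letters. The pattern has dimension $d$, because any positive balanced weight plus a large multiple of $w$ follows the lifted steps. Incomparable sequences give cones with disjoint interiors. All winners have multiplicity $2$, so there are only finitely many patterns $\CP_\gamma$.

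Let $L_\gamma$ be the sum of the entries in the columns of $M_\gamma$ indexed by large letters. When $a$ beats $b$, column $a$ is added to column $b$. So at each step $L_\gamma$ increases, and at most doubles. In the lifted step the same column is added to a bounded number of small columns. Hence $\|M_\gamma\|=O(L_\gamma)$.

For each $n$, stop as soon as $L_\gamma\ge1/\eps_n$. The stopped cones $W_\gamma$ partition $W$ up to measure zero, and they satisfy $\|M_\gamma\|=O(1/\eps_n)$.

Let $\pi$ be the projection to the lengths of the small letters. Its kernel in the span of $C_0(\CP)$ is the span of $W$. Let $y\in\eta B_n$. For each stopped $\gamma$ there is $y'\in C_0(\CP_\gamma)$ with
\[
\pi(y')=\pi(y)\qquad\text{and}\qquad \|y'\|=O(\eta\eps_n).
\]
To find it, take a linear section of $\pi$ and add a multiple of a balanced weight which is positive exactly on the large letters. The constants are uniform because there are finitely many patterns.

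The vector $M_\gamma y'-y$ has norm $O(\eta)$. It lies in the span of $W$, where the forms $\ell_n$ are bounded. So for a fixed small $\eta$ we have $\ell_n(M_\gamma y')\le1/2$. It follows that the fibre of
\[
B_{n,\gamma}=B_n\cap M_\gamma C_0(\CP_\gamma)
\]
above any point of $\eta\,\pi(B_n)$ contains a translate of $W_\gamma\cap\frac12B_n$.

The volumes of these translates, summed over $\gamma$, are bounded below. The fibres of $B_n$ have bounded volume. By Fubini's theorem the sets $B_{n,\gamma}$ together fill a proportion of $B_n$ which is bounded below. We can therefore choose $\gamma_n$ so that the proportion of $E(\CP)$ in $B_{n,\gamma_n}$ tends to $1$, and so that $\CP'=\CP_{\gamma_n}$ is constant. The forms $\ell_n\circ M_{\gamma_n}$ give a concentrating sequence on $\CP'$.

It remains to compute its profile. Forms which factor through $\pi$ keep their orders of magnitude, since $\pi(B_{n,\gamma_n})$ lies between $\eta\,\pi(B_n)$ and $\pi(B_n)$. Every other form has order at least $\eps_n$. Indeed, for some $c>0$ the new convex body contains all balanced weights of norm at most $c\eps_n$ which are supported on large letters. Finally, the large letter with the largest column sum has size $O(1/L_{\gamma_n})=O(\eps_n)$. So $d_1,\dots,d_{h-2}$ are unchanged and $d_{h-1}$ increases.\qed

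\section{Twisting along an annulus}\label{sec:twist}

In this section we exclude the conclusion of Proposition~\ref{prop:full}.

\begin{prop}\label{prop:notfull}
No pattern of dimension $d$ has an exceptional set of full measure.
\end{prop}

Suppose that $\CP$ is such a pattern. Leaves which are finite trees persist under perturbation, so no balanced weight has one. By Lemma~\ref{lem:local}, \emph{every} generic balanced weight is exceptional and minimal.

Choose a generic balanced weight for which the number of loose ends lying in finite components is as large as possible. Remove these components by cuts. They are present in $\CP$ for the image of every positive weight of the new pattern, and by maximality no other finite component appears for generic weights. Replacing $\CP$ by the new pattern, we may assume:
\begin{quote}
($*$) \quad For every generic balanced weight, $\Gamma(y)$ is a forest, all its components are dense, and the Rips machine does not halt.
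\end{quote}

\subsection{Cutting across a spiral}

Take a positive integer balanced weight $y^0$. Its leaves are finite, and none is a tree. Since $\chi(y^0)=0$, a leaf $\Lambda$ through an irrational point has exactly one cycle. The holonomy of this cycle is the identity. Counting the vertices of $\Lambda$ in each letter defines a balanced weight $e\ne0$.

Remove an edge $f$ of the cycle from $\Lambda$, and let $y$ be generic and close to $y^0$. The remaining tree persists in $\Gamma(y)$, and sliding it gives parallel copies $\Lambda_t$. We call $t$ the \emph{level}. The only edges leaving $\Lambda_t$ are a copy $f_t$ of $f$, which goes to $\Lambda_{t+\tau}$, and the copy $f_{t-\tau}$. Here $\tau\ne0$ by ($*$), and $\tau$ tends to $0$ as $y$ tends to $y^0$. We may assume that $\tau>0$, and that the $\Lambda_t$ are defined and disjoint for $|t|\le10\tau$. Adding $\theta e$ to $y$ inserts a new interval of levels, of length $\theta$, at level $0$.

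Remove the edges $f_t$ for $-\tau\le t<0$. We call the components of the remaining graph \emph{pieces}. Each removed edge leaves a \emph{lower port} on $\Lambda_t$ and an \emph{upper port} on $\Lambda_{t+\tau}$. Taking levels modulo $\tau$, we obtain a circle of lower ports and a circle of upper ports, both of length $\tau$.

\begin{lem}
Every piece is finite.
\end{lem}

\begin{proof}
Let $J$ be the largest open interval of levels through which $\Lambda_0$, with its two edges $f$, can be slid. Consider a reduced path which meets some $\Lambda_t$, $t\in J$, far from its endpoints. It follows the spiral towards level $0$ in one direction, and so it crosses a removed edge. Hence an infinite piece would contain a ray avoiding all these $\Lambda_t$. After deleting them, Theorem~\ref{thm:glp} would give a minimal component $Y$ of the remaining graph.

At each end of $J$ the sliding tree meets a junction. So finitely many cuts turn $Y$ into a subpattern $\CP_Y$. Its weight does not change when a small multiple of $e$ is added to $y$.

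As in Lemma~\ref{lem:cost}, assign to each vertex outside $Y$ an edge leading closer to $Y$. The contribution of $Y$ to $\chi$ is at most $0$, and $\chi(y)=0$. Therefore $Y$ is balanced, and almost every edge not in $Y$ is assigned to a vertex. A reduced path between two vertices of $Y$, made of edges not in $Y$, must contain an unassigned edge. Since such a path could be slid, there is none.

So each component of the graph formed by the edges not in $Y$ contains exactly one vertex of $Y$. This graph has no minimal component, and by Theorem~\ref{thm:glp} its components are trees of bounded size. Collapsing them turns $\CP$ into $\CP_Y$ with some letters subdivided.

Thus restriction to $Y$ maps the span of $C_0(\CP)$ onto that of $C_0(\CP_Y)$, and near $y$ the set $E(\CP)$ is the preimage of $E(\CP_Y)$. The restriction kills $e$, so $\CP_Y$ has dimension less than $d$. By (H), the set $E(\CP)$ has measure zero near $y$, a contradiction.
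\end{proof}

\subsection{Gluing back}

By Theorem~\ref{thm:glp}, all but finitely many pieces belong to finitely many \emph{families}. Each family is the product of a finite tree with an open interval; there is no reflection, since $\Gamma(y)$ is a forest. A family $b$ has a width $x_b$ and a \emph{type} $(r_b,l_b)$, the numbers of lower and upper ports of its pieces. Each circle of ports reads a cyclic word in the families and their inverses. We have
\begin{equation}\label{eq:widths}
\sum_b r_bx_b=\sum_b l_bx_b=\sum_b x_b .
\end{equation}
The first two sums are $\tau$, the length of the circles. The third is the value of $\chi$ after the removal of the edges, which is also $\tau$.

Given any positive solution $x$ of \eqref{eq:widths}, we can give the families the widths $x$ and glue the lower circle to the upper one by an arbitrary rotation $\theta$.

\begin{lem}\label{lem:reglue}
For a dense set of pairs $(x,\theta)$, the graph obtained in this way is a forest without finite components.
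\end{lem}

\begin{proof}
Stretch each family linearly to its new width. This changes the metric on the letters and bands of $\CP$. All attaching maps remain isometric, except along the removed interval of edges. The two sides of that interval have equal lengths by the first equality in \eqref{eq:widths}, so it can be put back isometrically. We obtain a positive weight of $\CP$ with the same pieces. It is balanced by the second equality. Adding $\theta e$, for $\theta\ge0$, lengthens the spiral and turns the gluing by $\theta$.

The resulting weight is a rational linear function of $(x,\theta)$. The image of this linear map contains the generic weight $y$, so it is the whole span of $C_0(\CP)$. Hence the weight is generic for a dense set of pairs, and ($*$) applies.
\end{proof}

We shall use the lemma for solutions of \eqref{eq:widths} in which some widths vanish. Each time we exhibit a finite component which persists for all nearby pairs with positive widths.

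\subsection{Counting ports}

Every piece has a port, and by \eqref{eq:widths} the average number of ports is $2$. If every family had exactly two ports, the leaves would be chains of bounded pieces, and the machine would halt. So some family $z$ has a single port. By symmetry we assume that $z$ has type $(1,0)$. We call the complement of $z$ in the lower circle the \emph{window}. It is a closed arc.

In the next definition all sums run over the families other than $z$. Put
\begin{equation}\label{eq:kappa}
\kappa=\max\Big\{\frac{\sum l_bx_b}{\sum x_b}\ \Big|\ x\ge0,\ x\ne0,\ \sum r_bx_b=\sum x_b\Big\}.
\end{equation}
When this ratio exceeds $1$, setting $x_z=\sum l_bx_b-\sum x_b$ completes $x$ to a solution of \eqref{eq:widths}. The ratio is then the length of the circle divided by that of the window. The original widths show that $\kappa>1$.

\begin{lem}\label{lem:pure}
A piece with no lower port has at least $\kappa$ upper ports.
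\end{lem}

\begin{proof}
Use widths which realize $\kappa$. If the piece has fewer than $\kappa$ ports, they leave a gap in the upper circle which is longer than the window. Glue the window inside this gap. Every port of the piece then faces the interior of $z$. This gives a finite component, contrary to Lemma~\ref{lem:reglue}.
\end{proof}

Slide a piece to one end of its family, and delete the vertices which have reached an end of a letter. The remaining subtrees divide the ports into \emph{classes}. A remaining vertex has no edges other than limits of those of the sliding piece. So each class is the set of all ports of some piece. We say that the family \emph{breaks} at this end if at least two classes contain upper ports.

\begin{lem}\label{lem:break}
Suppose that a family $b$ with at least $\kappa$ upper ports breaks at one of its ends. Then $b$ has type $(0,2\kappa)$, and at that end there are two classes of $\kappa$ ports each.
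\end{lem}

\begin{proof}
Let $(r,l)$ be the type of $b$, so that $l\ge\kappa$.

\smallskip
\emph{Suppose $r=0$.} By \eqref{eq:widths} some family has type $(r',l')$ with $r'\ge2$. Give it width $1$, and give $b$ width $r'-1$. Then \eqref{eq:kappa} yields $(r'-1)l+l'\le r'\kappa$, so $l\le2\kappa$. By Lemma~\ref{lem:pure} each class has at least $\kappa$ ports, and the conclusion follows.

\smallskip
\emph{Suppose $r=1$.} Using $b$ alone in \eqref{eq:kappa} gives $l\le\kappa$. Of two classes containing upper ports, one has no lower port. It has fewer than $\kappa$ upper ports, contrary to Lemma~\ref{lem:pure}.

\smallskip
\emph{Suppose $r\ge2$.} If a lower and an upper occurrence of $b$ had opposite orientations, gluing one onto the other would join two ports of the same piece. This cycle would persist, contrary to Lemma~\ref{lem:reglue}. So all occurrences of $b$ have the same orientation. Reversing both circles if necessary, we assume that $b$ breaks at its terminal end.

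By \eqref{eq:widths} there is a family $a$ of type $(0,k)$, and $k\ge\kappa$ by Lemma~\ref{lem:pure}. Take $x_b=1$ and $x_a=r-1$. Then \eqref{eq:kappa} gives $(r-1)k+l\le r\kappa$, so $k=l=\kappa\ge2$. Put $x_z=r(\kappa-1)$, and give all other families width zero. The window reads $b^r$. The upper circle consists of $\kappa$ copies of $b$ and $\kappa$ copies of $a^{\pm1}$.

Suppose that two copies of $b$ were adjacent in the upper circle. We could place the window over both of them. It would then cover a length at most $r-2$ in the copies of $a^{\pm1}$. An interval of pieces of $a$ would have all their ports facing the interior of $z$, which is impossible. So $b$ and $a^{\pm1}$ alternate.

Of two classes containing upper ports, let $X$ be one which does not contain the lower port at the terminal end of the window. Choose an upper copy of $b$ whose terminal port is not in $X$. Glue the window to the second half of this copy, the following $a^{\pm1}$, and the first half of the next $b$.

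Now all upper ports of $X$ face the interior of $z$. The lower ports of $X$ lie at some of the positions $1,\dots,r-1$ of the window, so they face interior points of that copy of $a^{\pm1}$. The other ports of the corresponding pieces of $a$ face the interior of $z$. Thus the piece with ports $X$ lies in a finite component, contrary to Lemma~\ref{lem:reglue}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:notfull}}

We return to the original weight $y$. The \emph{span} of a set of upper ports of a piece is the smallest subtree containing the vertices which carry them.

When a span is slid in $\Gamma(y)$ by at most $\tau$, its extremities remain in the spiral and run along the upper circle at unit speed. A reduced path which enters the levels near $0$ has to follow the spiral, so the span meets these levels only along its terminal branches. After lengthening or shortening each of these branches by at most one turn, the slid tree is again the span of a set of upper ports of one piece.

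The span of two or more ports cannot be slid through a whole interval $[0,\tau]$. To see this, consider the path joining two of the ports. If they move in opposite directions, they meet, and we obtain a cycle. If they move in the same direction, we obtain at time $\tau$ a reduced path of the same length, whose two ends have both been moved one turn up, or both one turn down. This is impossible in a forest.

So the sliding stops because a vertex of the span reaches an end of its letter. This happens at an end of a family. The vertex is not an extremity of the span, so it separates the ports, and the family breaks there.

\smallskip

By \eqref{eq:kappa}, some family has at least $\kappa>1$ upper ports. Slide their span until it stops. Lemma~\ref{lem:break} provides a piece whose set of ports $X$ consists of exactly $\kappa$ upper ports.

Starting from this piece at time $0$, slide the span of $X$ until it stops at a time $s_1>0$. By Lemma~\ref{lem:break}, just before $s_1$ the set $X$ is contained in the set $Z$ of ports of a piece of type $(0,2\kappa)$. At time $s_1$ the set $Z$ is divided into two classes $Z_1,Z_2$ of size $\kappa$, both of which meet $X$. They also both meet $Z\setminus X$.

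Now slide the span of $Z$ backwards until it stops at a time $s_0<s_1$. We have $s_0\ge0$, since the piece at time $0$ has only $\kappa$ ports. By Lemma~\ref{lem:break}, the set $Z$ is again divided into two classes of size $\kappa$. The span of $X$ is intact at time $s_0$, so these classes are $X$ and $Z\setminus X$.

In the span of $Z$, the sets $X$ and $Z\setminus X$ thus lie in disjoint subtrees. The segment joining these subtrees is contained in the spans of both $Z_1$ and $Z_2$. But these two spans are disjoint, a contradiction.\qed

\section{Proof of the Main Theorem}

We can now complete the induction.

\begin{thm}\label{thm:full}
Let $\CP$ be any pattern. Outside a closed set of measure zero, every balanced weight of $\CP$ has one of the following two properties:
\begin{enumerate}
\item[(1)] some leaf is a finite tree;
\item[(2)] the Rips machine halts, and finitely many collapses lead to a quadratic pattern.
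\end{enumerate}
In particular, the closure of $E(\CP)$ has measure zero.
\end{thm}

\begin{proof}
The exceptional set is empty in dimension $1$. Under hypothesis (H), Propositions~\ref{prop:full} and \ref{prop:notfull} show that it has measure zero in dimension $d$. So it has measure zero for every pattern.

By Lemma~\ref{lem:local}(1), a generic weight which is not exceptional satisfies (1) or (2). In both cases so does a neighbourhood of it. The complement of the union of these neighbourhoods is closed and has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C_*$ be one of the cones $C$ and $C_0$. Let $y$ be generic in $C_*$, with independent generators and a minimal component of Levitt type. Letters whose length vanishes on $C_*$ are deleted. Independence implies that $\Gamma(y)$ is a forest.

Finitely many cuts turn the pattern of $\CK$ into a disjoint union, one of whose terms $\CP_1$ is the Levitt component. Let $C_*'$ be the corresponding cone of this union. By Theorem~\ref{thm:glp}(2), the restriction of $y$ to $\CP_1$ is balanced, and so it belongs to $E(\CP_1)$.

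Since $y$ is generic, restriction maps the whole of $C_*'$ into $C_0(\CP_1)$. This linear map is onto, because a balanced weight of $\CP_1$ can be extended by zero. By Theorem~\ref{thm:full}, the preimage of $E(\CP_1)$ has measure zero. There are only countably many sequences of cuts, so Lemma~\ref{lem:moves} finishes the proof.
\end{proof}

\section{Applications to geometric trees and special families}\label{sec:appl}

In this section we apply Theorem~\ref{thm:full} to the three situations mentioned in the introduction.

\subsection{Geometric trees}

A system $\CK=(K,\CA)$ on a compact tree defines an $\R$-tree $T_\CK$ with an action of the free group on $\CA$. Its arc stabilizers are trivial if and only if the generators are independent. If $T$ is a geometric, minimal, very small tree with dense orbits, then its heart is a finite tree, and $T=T_\CK$ for the system $\CK$ induced on the heart \cite[\S\S4--6]{chl}. Every positive weight of the heart defines a new system, and hence a new tree.

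\begin{cor}\label{cor:trees}
Let $T$ be a geometric, minimal, very small $F_N$-tree with dense orbits, and let $C_0$ be the balanced cone of its heart with respect to a basis. The positive weights in $C_0$ whose tree has trivial arc stabilizers and a Levitt component lie in a closed set of measure zero.
\end{cor}

\begin{proof}
For such a weight, $\Gamma(y)$ is a forest. Minimal components contribute $0$ to $\chi(y)$ by Theorem~\ref{thm:glp}, and a family of finite leaves would contribute its width. So there is no finite leaf, and $y$ is exceptional.
\end{proof}

\subsection{Systems with symmetries}

A \emph{symmetry} of a pattern permutes the letters, possibly inverting them, and permutes the equations accordingly, possibly exchanging or inverting their two sides. It acts on $\Gamma(y)$ whenever it fixes $y$.

\begin{cor}
Let $G$ be a finite group of symmetries of $\CP$. Assume that, for positive invariant weights, only finitely many vertices and edges of $\Gamma(y)$ have a non-trivial stabilizer. Then $E(\CP)$ has measure zero in the cone of $G$-invariant balanced weights.
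\end{cor}

\begin{proof}
Take a generic invariant balanced weight. Subdivide the letters and bands at the points with non-trivial stabilizer, and at the endpoints of such edges. The new lengths are rational linear functions of the old ones, so the invariant balanced weights of the new pattern parametrize a neighbourhood of the given weight.

Now $G$ acts freely on letters and bands, and its invariant balanced weights are the balanced weights of the quotient pattern. The graph is a finite covering of the graph of the quotient. Hence an exceptional weight gives an exceptional weight of the quotient, to which Theorem~\ref{thm:full} applies.
\end{proof}

For example, consider $n$ translations $[a_i,b_i]\to[L-b_i,L-a_i]$ of an interval $[0,L]$, with $\sum(b_i-a_i)=L$. The reflection of $[0,L]$ fixes one vertex, and one edge in each band. So, for every $n$ and every prescribed order and set of coincidences among the endpoints, the Levitt systems have measure zero. For $n=3$ these are the systems which arise from centrally symmetric surfaces of genus three in Novikov's problem \cite{dyn,skr}.

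\subsection{Interval translations}

Let $S$ be a piecewise isometry of an interval $I$ into itself, with finitely many branches, some of which may reverse orientation. Its branches form a system of isometries. The positive weights of this system describe the maps with the same orientations and the same order, coincidences included, of the endpoints of the branches and of their images.

Every weight is balanced. No leaf is a finite tree, since each vertex of a leaf has an outgoing edge. Up to finite sets, the set $D_k$ of the Rips machine is $S^k(I)$. Theorem~\ref{thm:full} therefore gives the following.

\begin{cor}
In each such family, almost every map satisfies $S^{k+1}(I)=S^k(I)$, up to a finite set, for some $k$.\qed
\end{cor}

The case with no flips and no coincidences is the statement conjectured in \cite{bk}.

\end{document}
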